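\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{setup}[thm]{Set-Up}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\sirr}{\mathrm{stab.irr}}
\newcommand{\uirr}{\mathrm{uni.irr}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\Bs}{\mathrm{Bs}}

\begin{document}

\title{On Irrationality of Hypersurfaces of General Type}
\author{Claude}
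\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset \PP^{n+1}$ be a very general hypersurface of dimension $n\geq 3$ and degree $d\geq 20000$. We prove that $\sirr(X)=\irr(X)=d-1$ whenever $X$ is of general type, that is, for $d\geq n+3$. For $d\geq n+1000$ we also compute $\uirr(X)$: it equals $d-1$ if $d\geq 2n$, and $d-2$ otherwise.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$. Its \textit{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow \PP^n$. We study it together with three variants, due to Bastianelli \cite{Bas} and Yang \cite{Yang}:
\begin{align*}
\sirr(X)&=\min\{\irr(X\times \PP^r)\mid r\geq 0\},\\
\uirr(X)&=\min\{\irr(T)\mid T\dashrightarrow X \text{ dominant},\ \dim T=n\},\\
\corr(X)&=\min\{\deg(\Gamma\to \PP^n)\mid \Gamma\subset \PP^n\times X\}.
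\end{align*}
In the last line $\Gamma$ is irreducible of dimension $n$ and dominates both factors. By \cite[Lemma 3.2]{Yang} and \cite[Lemma 2.2]{Bas},
\[ \corr(X)=\uirr(X)\leq \sirr(X)\leq \irr(X).\]

Now let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$. Projection from a point of $X$ gives $\irr(X)\leq d-1$. Equality holds for $d\geq 2n+1$ by \cite{BCD}, \cite{BDELU}. Yang \cite{Yang}, extending the case of surfaces \cite{Bas}, proved that all four invariants equal $d-1$ for $d\geq 2n+2$. For smaller degrees there are lower bounds, such as $d-n$ from \cite{BCD} and the bounds obtained by degeneration in \cite{CS}, \cite{Fia}. See \cite{CM} for a survey.

We first show that in large degree the conclusion of Yang's theorem holds down to $d=2n$ and no further, and we compute the answer beyond that point.

\begin{mainthm}\label{A}
Let $X\subset \PP^{n+1}$ be very general of dimension $n\geq 3$ and degree $d\geq 20000$. If $d\geq n+1000$, then
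\[ \corr(X)=\uirr(X)=\begin{cases} d-1 & \text{if } d\geq 2n,\\ d-2 & \text{if } d\leq 2n-1.\end{cases}\]
\end{mainthm}

The drop is caused by the lines on $X$, through a construction known for surfaces \cite{LP}, \cite{Bas}. The other two invariants do not drop.

\begin{mainthm}\label{B}
Let $X\subset \PP^{n+1}$ be very general of dimension $n\geq 3$ and degree $d\geq 20000$. If $d\geq n+3$, then
\[ \sirr(X)=\irr(X)=d-1.\]
\end{mainthm}

Since \cite{Yang} covers $n\leq 2$ in large degree, this has the following consequence.

\begin{maincor}
For all but finitely many pairs $(n,d)$ with $d\geq n+3$, a very general hypersurface $X\subset\PP^{n+1}$ of degree $d$ satisfies $\irr(X\times \PP^r)=d-1$ for every $r\geq 0$.
\end{maincor}

We expect both theorems to hold for all $d\geq n+3$, $n\geq 3$, but we do not prove this. Our estimates do not reach $d<20000$, nor, for Theorem \ref{A}, the strip $n+3\leq d<n+1000$.

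The earlier proofs begin by deducing from the Cayley--Bacharach property that the fibres of a correspondence are collinear. This needs $d$ to be about $2n$; for $d=n+3$ the property only says that a fibre is linearly dependent. We restrict the correspondence to a line in $\PP^n$ and estimate the bigraded Hilbert function of the resulting curve in $X\times\PP^1$. An upper bound comes from Clifford's theorem and from varying the equation of $X$, as in the work of Clemens, Ein and Voisin \cite{Cl}, \cite{Ein}, \cite{V1}. (Guo, Hou and Xie \cite{GHX} use such variations for a different comparison of heights.) A lower bound comes from Castelnuovo's method of hyperplane sections and two theorems of Green. Together the bounds force collinearity. We then study the residual points on the lines, following the plan of \cite{BCD}, \cite{BDELU}, \cite{Yang}.

The two bounds are established in \S2. They are applied to correspondences in \S3, and Theorems \ref{A} and \ref{B} are deduced in \S4.

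\section{Pencils}

From now on $n\geq 3$, $d\geq\max(n+3,20000)$, $\PP=\PP^{n+1}$, and $X=\{F=0\}\subset\PP$ is very general. In particular we may take the coefficients of $F$ algebraically independent over $\QQ$. Let $t$ be a coordinate on $\PP^1$ and put $K=\CC(t)$.

\begin{definition}
A \textit{pencil} on $X$ is a smooth connected projective curve $C$ with a morphism $\nu=(f,\pi):C\to X\times\PP^1$, birational onto its image, such that $f$ and $\pi$ are nonconstant. We write
\[ H=f^*\OO(1),\quad \Phi=\pi^*\OO(1),\quad h=\deg H,\quad m=\deg\Phi,\quad \gamma=g(C)+m-1.\]
A general fibre of $\pi$ is a set $Z\subset X$ of $m$ points. We define $u$ by $\langle Z\rangle=\PP^{u-1}$.
\end{definition}

A \textit{form of type $(a,\theta)$} is a section of $\OO(a,\theta)$ on $\PP\times\PP^1$, that is, a form of degree $a$ whose coefficients are polynomials in $t$ of degree at most $\theta$. Let $r_T(a,\theta)$ be the number of conditions that $T\subset \PP\times\PP^1$ imposes on such forms. We write $r_C$ for $r_{\nu(C)}$, and $r_T(a)$ for the Hilbert function of $T\subset\PP$.

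Let $\Pi\subset\PP$ be a general hyperplane and $D=\nu(f^{-1}\Pi)$. This is a set of $h$ points with distinct finite $t$-coordinates. Multiplication by the equation of $\Pi$ gives
\begin{equation}\label{sum}
r_C(a,\theta)\geq \sum_{j=0}^a r_D(j,\theta).
\end{equation}
Since $C$ is irreducible, monodromy acts transitively on $Z$ and on $D$.

\begin{lem}\label{fibre}
The set $Z$ imposes independent conditions on forms of some degree at most $2m/u+1$. If it does so in degree $a$, then
\[ \gamma\leq ah \quad\text{and}\quad r_C(a,\theta)\leq ah-\gamma+m(\theta+1).\]
\end{lem}

\begin{proof}
Averaging over the monodromy translates of a basis contained in $Z$ shows that every $Z'\subset Z$ has linear rank at least $|Z'|u/m$. By the Rado--Horn theorem \cite{Horn}, $Z$ can therefore be partitioned into $j=\lceil m/u\rceil$ linearly independent sets. Fix $p\in Z$. An independent set not containing $p$ is covered by two hyperplanes missing $p$, and one such hyperplane covers the rest of the set containing $p$. So forms of degree $2j-1$ separate $p$ from the other points.

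For the second assertion, $\pi_*\OO(aH)$ has rank $m$ and degree $ah-\gamma$. It is generically generated by sections, so its summands are nonnegative.
\end{proof}

We now vary $F$. Derivations of the field $\CC$ act on polynomials through their coefficients. By algebraic independence, we can attach to each form $G$ of degree $d$ a derivation $\partial_G$ of $\CC$, depending $\CC$-linearly on $G$, with $\partial_GF=G$. For $G=\sum t^iG_i$ of type $(d,\theta)$ we put $\partial_G=\sum t^i\partial_{G_i}$. Again $\partial_GF=G$. These operators commute with coordinate changes defined over $\QQ$.

Let $\nu$ be a finite map from a smooth projective curve $C$ to $\PP$ or $\PP\times\PP^1$, and let $N=\operatorname{coker}(d\nu)$. Locally on $C$, a derivation of $\CC$ extends to $\OO_C$, uniquely up to a vector field. Applying extensions of $\partial_{G_i}$ to the affine coordinates of $\nu$ thus defines $\kappa(G_i)\in H^0(N)$. For maps to $\PP\times \PP^1$ we put $\kappa(G)=\sum t^i\kappa(G_i)\in H^0(N(\theta\Phi))$. If a form $P$ vanishes on $\nu(C)$, the chain rule gives
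\begin{equation}\label{chain}
dP(\kappa(G))=-(\partial_GP)|_C.
\end{equation}
Taking $P=F$, we see that for a pencil \textit{$r_C(d,\theta)$ is at most the rank of $\kappa$}, even if $N$ is replaced by $N/\text{torsion}$.

A sheaf on $C$ that is generically generated by sections has $h^0\leq \deg+\operatorname{rank}$. For a pencil, $N(-H)$ is generically generated, of rank $n+1$ and degree $h+2\gamma$. Hence all its subsheaves have degree at most $h+2\gamma$. Passing to the subsheaf generated by sections, we get for $N'\subset N$ and $j\in\{0,1\}$
\begin{equation}\label{hzero}
h^0(N'(\theta\Phi-jH))\leq h+2\gamma+\big((1-j)h+m\theta+1\big)\operatorname{rank}N'.
\end{equation}

\begin{lem}\label{upper}
Every pencil satisfies the following, for all $\theta\geq 0$.
\begin{enumerate}
\item $r_C(d,\theta)\leq \gamma+2h+m(\theta+1)+n(h^0(H)+m\theta)$.
\item If $u\geq 2$ and $Z$ imposes independent conditions in degree $a$, then
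\[ r_C(d,\theta)+r_C(a,\theta)\leq ah+(m+n)u(h/m+\theta+1).\]
\item Suppose that $D$ lies on a reduced curve $E\subset\PP\times\PP^1$ whose components all dominate $\PP^1$. If $\delta=\deg(E\to\PP^1)$ and $e=\deg\OO_E(1,0)$, then
\[ r_C(d,\theta)\leq (n+1)(\delta+m)(\theta+1)+(n+2+2\delta)e+2h+2\gamma.\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose general coordinates $x_0,\dots,x_{n+1}$ defined over $\QQ$. The map $((x_0:x_1),\pi):C\to\PP^1\times\PP^1$ has the same ramification divisor as $\nu$. So there is an exact sequence
\[ 0\to \OO(H)^{\oplus n}\to N/\text{torsion}\to \omega_C(2H+2\Phi).\]
Twist by $\theta\Phi$. The last term then has $\gamma+2h+m(\theta+1)$ sections, and $h^0(H+\theta\Phi)\leq h^0(H)+m\theta$.

(2) Put $z_i=x_i/x_0$, and extend $\partial_G$ to $\CC(C)$ by $\partial_Gt=0$. The section $\kappa(G)$ comes from the first term of the sequence when $\partial_Gz_1=0$, and its components are then $x_0\partial_Gz_i$ for $i\geq2$. Requiring these to vanish for $2\leq i<u$ is at most $(u-2)(h+m\theta+1)$ further conditions.

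All the $z_i$ lie in the $K$-span of $1,z_1,\dots,z_{u-1}$. Under these conditions, so do all the $\partial_Gz_i$. The remaining components, at most $n$ in number, are therefore sections of $\mathcal U(\theta)$ for a fixed subbundle $\mathcal U\subset\pi_*\OO(H)$ of rank $u$. Its summands have degree at most $h/m$, so $h^0(\mathcal U(\theta))\leq u(h/m+\theta+1)$. Altogether
\[ r_C(d,\theta)+m(\theta+1)\leq\gamma+(m+n)u(h/m+\theta+1).\]
Now add the inequality of Lemma \ref{fibre}.

(3) Let $N_E$ and $\kappa_E$ refer to the normalization of $E$. A component of $E$ with degrees $\delta_i,e_i$ projects birationally into $\PP^1\times\PP^1$, so its genus $g_i$ satisfies $g_i+\delta_i-1\leq\delta_ie_i$. As $N_E$ is globally generated, $\kappa_E$ has rank at most
\[ (n+2+2\delta)e+(n+1)\delta(\theta+1).\]
For $p\in D$, let $v_G(p)$ be the tangent vector to $\PP\times\PP^1$ obtained by applying $\sum t(p)^i\partial_{G_i}$ to the affine coordinates of $p$. It represents the values of both $\kappa(G)$ and $\kappa_E(G)$ over $p$. For $G\in\ker\kappa_E$ it lies in a fixed space of dimension at most one, so $h$ further conditions make all the $v_G(p)$ vanish. Then $\kappa(G)\in H^0(N(\theta\Phi-H))$, and we conclude by \eqref{hzero}.
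\end{proof}

For the lower bound we need the following results of Green. They are the hyperplane restriction theorem of \cite{G2} in a special case, and the case $p=0$ of \cite[Theorem 2]{G1}.

\begin{thm}\label{green}
Let $V$ be a space of forms of degree $s$, of codimension $c$, over an algebraically closed field of characteristic zero. If $c<\binom{s+2}{2}$, its restriction to a general hyperplane has codimension at most $s$. If $V$ is base point free, it generates all forms of degree $s+c$.
\end{thm}

\begin{setup}\label{setup}
We are given a pencil with $m\leq d$ and $h\geq d^3$, and integers $s,q$ with $3\leq s\leq d/6$ and $1\leq q\leq\binom{s+2}{2}$. Put
\[ \theta=\lfloor h/q\rfloor,\qquad w(a)=r_D(a,\theta),\qquad \rho(a)=\frac{r_C(a,\theta)}{dh}.\]
Let $\Bs$ be the common zero set of the forms of type $(s,\theta)$ vanishing on $\nu(C)$. We call a component $\Sigma$ of $\Bs$ containing $\nu(C)$ \textit{bad} if $\dim\Sigma\geq3$, or if $\Sigma$ is a surface contained in $X\times\PP^1$.
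\end{setup}

Let $\Sigma\supset\nu(C)$ be any component of $\Bs$, with general fibre $\Sigma_t\subset\PP$. Then
\[ (\theta+1)r_{\Sigma_t}(s)\leq r_\Sigma(s,\theta)=r_C(s,\theta)\leq sh+m\theta+1,\]
and therefore
\begin{equation}\label{small}
r_{\Sigma_t}(s)\leq sq+m.
\end{equation}

\begin{prop}\label{lower}
In Set-Up \ref{setup}, suppose that no component is bad. Then one of the following holds.
\begin{enumerate}
\item[(I)] $\rho(a)\geq (a-6s)/d$ for all $a\leq d$.
\item[(II)] There is a curve $E\supset D$ as in Lemma \ref{upper}(3), with $e\leq h/s$ and $\sigma:=\delta(\theta+1)/h<1$, such that for $2s\leq a\leq d$
\[ \rho(a)\geq\int_0^{(a-2s)/d}\min(1,\sigma+x)\,dx-\frac{5s^2}{d^2}.\]
\end{enumerate}
\end{prop}

\begin{proof}
If $w(6s)=h$, then (I) follows from \eqref{sum}. Otherwise let $a_1\geq 6s$ be the largest integer at most $d$ with $w(a_1)<h$, and put $c=a_1-3s$.

Let $S$ be the homogeneous coordinate ring of $\Pi_K$. Let $J\subset S$ be the ideal for which $J_j$ is the $K$-span of the forms of type $(j,\theta)$ vanishing on $D$. Let $V_j\subset\Pi\times\PP^1$ be the closure of the zero set of $J_j$ in $\Pi_K$. Multiplying a monomial basis of $(S/J)_j$ by $1,\dots,t^\theta$ shows that
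\begin{equation}\label{rank}
(\theta+1)\dim_K(S/J)_j\leq w(j).
\end{equation}
For $j\geq s$ we have $V_j\subset\Bs\cap(\Pi\times\PP^1)$. Since no component is bad and $\Pi$ is general, near each $p\in D$ this intersection has dimension at most one and meets $X\times\PP^1$ only at $p$.

\smallskip
\textit{Step 1. If $p\in D$ and $G\in J_{a_1}$ has coefficients regular at $t(p)$, then $G(p)=0$.}

Let $\mathcal J'\subset H^0(\OO_\Pi(a_1))\otimes\OO_{\PP^1}(\theta)$ be the subsheaf generated by the forms vanishing on $D$, and let $\mathcal J$ be its saturation. The quotient $\mathcal J/\mathcal J'$ is torsion and $H^1(\mathcal J')=0$. So some global section of $\mathcal J$ is congruent to $G$ modulo $\mathcal J'$ at $t(p)$ and lies in $\mathcal J'$ elsewhere. If $G(p)\neq0$, it separates $p$ from the rest of $D$. By monodromy every point of $D$ is then separated, contrary to $w(a_1)<h$.

\smallskip
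\textit{Step 2. We remove the surfaces from $V_s$.}

By \eqref{rank}, $\dim(S/J)_s<\binom{s+2}{2}$. Hence the zero set of $J_s$ in $\Pi_K$ has dimension at most one. Let $\Theta$ be the union of the two-dimensional components of $V_s$. It is disjoint from $D$. A general linear projection $\Pi\dashrightarrow\PP^2$ maps it finitely onto a divisor $\Theta'\subset\PP^2\times\PP^1$, possibly empty, that misses the image of $D$.

Since $w(s)<(\theta+1)\binom{s+2}{2}$, some nonzero form of type $(s,\theta)$ on $\PP^2\times\PP^1$ vanishes on the image of $D$. Factor it as $P_0Q$, where $P_0$ collects all the factors that define components of $\Theta'$. Then $P_0$ vanishes nowhere on $D$, and $J_s$ and $Q$ have finitely many common zeros in $\Pi_K$. Let $\ell$ be a general linear form with complex coefficients. The two parts of Theorem \ref{green}, applied over $\overline K$, give
\begin{equation}\label{artin}
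S_j=(J+(Q,\ell))_j\qquad (j\geq 2s).
\end{equation}

Let $\mathcal F_j$ be the span of the forms of type $(j,\theta)$ on $\Pi\times\PP^1$ that vanish on $D$, or are divisible by $Q$, or are divisible by $\ell$. Put
\[ \mathcal T_j=\operatorname{coker}\big(\mathcal F_j\otimes\OO_{\PP^1}\to H^0(\OO_\Pi(j))\otimes\OO_{\PP^1}(\theta)\big).\]
For $j\geq2s$ this sheaf is torsion, by \eqref{artin}. The image of the map is globally generated, so it has no $H^1$. As $\ell$ vanishes nowhere on $D$, we obtain
\begin{equation}\label{length}
\operatorname{length}\mathcal T_j\leq\operatorname{codim}\mathcal F_j\leq w(j)-w(j-1)\qquad(j\geq 2s).
\end{equation}

\smallskip
\textit{Step 3. We have $D\subset V_c$.}

By \eqref{length}, $\mathcal T_{2s}$ has length less than $h$. So there is $p\in D$ with $t(p)$ outside its support. By monodromy it is enough to prove that $p\in V_c$. Let $\OO$ be the local ring of $\PP^1$ at $t(p)$, and let $P=P_0\ell^{s-\deg P_0}$. For $j\leq a_1-s$ define
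\[ \mathfrak a_j=\{G\in S_j\mid GP\,S_{a_1-s-j}\subset J_{a_1}\}.\]
In these degrees $\mathfrak a$ is an ideal containing $J$ and $Q$. Let $M_j$ be the image in $S_j/\mathfrak a_j$ of the forms with coefficients in $\OO$. It is a free $\OO$-module.

The map $\ell:M_j\to M_{j+1}$ is bijective for $2s-1\leq j\leq c$. It is surjective by the choice of $p$. If $\ell G\in\mathfrak a_{j+1}$, then \eqref{artin} in degree $a_1-s-j\geq2s$ gives $G\,S_{a_1-s-j}\subset\mathfrak a_{a_1-s}$. Thus $G\in\mathfrak a_j$, which proves injectivity.

For coordinates $x_i$ on $\Pi$ we therefore have commuting operators $z_i=\ell^{-1}x_i$ on $M_{c-1}$. Put $\xi=\ell^{c-1}$. For a form $G$ of degree $c-1$ we have $G(z)\xi=G$, so $\xi$ generates $M_{c-1}$ over the algebra $A=\OO[z]\subset\operatorname{End}(M_{c-1})$. For $G$ of degree $c$ we have $\ell\,G(z)\xi=G$, so $G(z)=0$ whenever $G\in J_c$. Thus $\operatorname{Spec}A$ is a subscheme of $\Pi_\OO$, flat over $\OO$, on whose generic fibre $J_c$ vanishes. Its support lies in $V_c$.

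By Step 1, evaluation at $p$ with $\ell(p)=1$ is well defined on $M_{c-1}$ and $M_c$. It sends $\xi$ to $1$ and turns $z_i$ into multiplication by $x_i(p)$. Hence $p\in\operatorname{Spec}A$.

\smallskip
\textit{Step 4. Conclusion.}

Let $E$ be the union of the components of $V_c$ that meet $D$. They are curves dominating $\PP^1$, and none lies in $X\times\PP^1$. Since $D\subset E$, intersecting with $X\times\PP^1$ gives $h\leq de$. The form $Q$ vanishes on $E$, because $P_0Q$ does and $P_0$ has no zero on $D$.

By \eqref{artin}, the Hilbert function of the finite scheme $E_K$ has reached its final value $\delta$ in degree $2s$. So \eqref{rank} gives $w(2s)\geq\sigma h$. The curve $E$ does not depend on $\ell$, so $\{\ell=0\}$ meets it in $e$ points with distinct $t$-coordinates. For $j\leq c$ all of $\mathcal F_j$ vanishes at these points, whence $\operatorname{length}\mathcal T_j\geq e$. By \eqref{length},
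\[ w(j)\geq\sigma h+(j-2s)e\qquad(2s\leq j\leq c).\]
Taking $j=3s$ gives $\sigma<1$ and $e\leq h/s$. It also follows that
\[ w(j)\geq h\min\big(1,\sigma+(j-2s)/d\big)\]
for $2s\leq j\leq c$, and this is trivially true for $a_1<j\leq d$. For $c<j\leq a_1$ it fails by at most $(j-c)h/d$, because $w$ is nondecreasing. These errors add up to at most $\binom{3s+1}{2}h/d\leq5s^2h/d$. Now \eqref{sum} gives (II).
\end{proof}

\section{Correspondences}

Maps from smooth curves to $X$ form countably many families, and the general member of a covering family has a generically generated normal sheaf. So there is a countable union $X_0$ of proper subvarieties of $X$ with the following property: if $f:C\to X$ is nonconstant and $f(C)\not\subset X_0$, then $\omega_C\otimes f^*\omega_X^{-1}$ is effective. We call such a curve or pencil \textit{moving}. Since $d\geq n+3$, the bundle $H$ on a moving curve is special. Thus $g(C)\geq2$, and Clifford's theorem gives
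\begin{equation}\label{cliff}
h^0(H)\leq h/2+1.
\end{equation}

\begin{thm}\label{collinear}
For a moving pencil with $m\leq d$, the set $Z$ is collinear and $m>d/2+1$.
\end{thm}

\begin{proof}
Put $a_0=\lfloor d/2\rfloor$. It suffices to show that $Z$ fails to impose independent conditions in degree $a_0$. Indeed, a minimal dependent subset then has the Cayley--Bacharach property in degree $a_0$ and at most $2a_0+1$ points. By \cite[Lemma 2.4]{BCD}, such a set is collinear and has at least $a_0+2$ points. Only one line can contain so many points of $Z$, so by monodromy this line contains $Z$.

Suppose then that $Z$ imposes independent conditions in degree $a_0$. Base change by a general cover $\PP^1\to\PP^1$ multiplies $h$ by its degree and does not change the fibres, so we may assume $h\geq d^3$. Note that $u\geq2$, as $C$ is not rational. In Set-Up \ref{setup} take
\[ s=\lceil4\sqrt d\,\rceil,\qquad q=\min(64u,8m).\]
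Then $q\leq s^2/2$, $s\geq566$ and $s/d<0.0284$.

\smallskip
\textit{Step 1. A moving curve $T\subset X$ spanning a $\PP^{v-1}$ has $v\geq 3$ and degree $\delta>s(v-2)$.}

As its genus is at least two, $v\geq3$ and $\delta\geq4$. A general linear projection to $\PP^1$ makes its normalization into a pencil, for which both degrees equal $\delta$. If $\delta\leq s(v-2)$, a general hyperplane section imposes independent conditions in degree $s$, by the general position theorem \cite[Ch.~III]{ACGH}. Apply \eqref{sum}, Lemma \ref{fibre}, Lemma \ref{upper}(1) and \eqref{cliff} to this pencil, with $0$ in place of $\theta$. They give
\[ (d-s)\delta\leq(s+3)\delta+n(\delta/2+1)\leq(s+3+3d/4)\delta,\]
which is false.

\smallskip
\textit{Step 2. No component is bad.}

Let $\Sigma$ be bad and let $t$ be very general. By monodromy, each component $T$ of $\Sigma_t$ contains a point of the fibre $Z$. So $T$ is a moving curve or has dimension at least two. If it spans a $\PP^{v-1}$, then in both cases it contains an integral curve of degree greater than $s(v-2)$ with the same span. Castelnuovo's estimate \cite[Ch.~III]{ACGH} gives
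\[ r_T(s-1)\geq\sum_{j<s}j(v-2)\geq\frac v3\binom s2.\]
Order the components. Whenever one is not in the span of its predecessors, multiply the forms of degree $s-1$ by a linear form vanishing on the predecessors but not on it. This yields $r_{\Sigma_t}(s)\geq\frac u3\binom s2$. But
\[ \frac u3\binom s2-64us=\frac{us(s-385)}6\geq\frac{s^2}{10}>d,\]
contradicting \eqref{small}.

\smallskip
\textit{Step 3. The case $u\leq m/8$.}

Both alternatives of Proposition \ref{lower} give $\rho(d)\geq0.44$ and $\rho(a_0)\geq0.094$. Here $q=64u$. If $Z$ imposes independent conditions in degree $a$, Lemma \ref{upper}(2) gives
\[ \rho(d)+\rho(a)\leq\frac ad+\frac{2u}m+0.032.\]
If $m/u\geq2000$, take $a=a_0$ to get $0.534\leq0.533$. If $8\leq m/u<2000$, take $a\leq2m/u+1$ as in Lemma \ref{fibre}. Then $a/d+2u/m<0.27$, contradicting $\rho(d)\geq0.44$.

\smallskip
\textit{Step 4. The case $u>m/8$.}

Now $q=8m$, so $m(\theta+1)\leq h/8+d$. Also $\gamma\leq17h$ by Lemma \ref{fibre}. Lemma \ref{upper}(1) and \eqref{cliff} give $\rho(d)<0.63$, which excludes alternative (I). In alternative (II) we have $\delta<q\leq8d$ and $e\leq h/566$, so Lemma \ref{upper}(3) gives $\rho(d)<\sigma+0.16$. On the other hand, (II) says that
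\[ \rho(d)\geq\frac12+\sigma-\frac{\sigma^2}2-0.062.\]
This exceeds $0.63$ if $\sigma\geq1/2$, and it exceeds $\sigma+0.16$ if $\sigma\leq1/2$.
\end{proof}

Next we limit the ways in which $X$ can split on a ruled surface. Consider a nonconstant family of lines parametrized by $\PP^1$, whose general member is not in $X$. Its tautological bundle is $\OO(-a_0)\oplus\OO(-a_1)$ with $0\leq a_0\leq a_1$, spanned by polynomial vectors $v_0(t),v_1(t)$ of degrees $a_0,a_1$. Let $W$ be the associated ruled surface and $C_0$ the section defined by $v_0$.

\begin{lem}\label{ruled}
Write the pull-back of $X$ to $W$ as $\mu C_0+A+B$. Assume that $A,B$ are effective, do not contain $C_0$, and have degrees $a\geq b$ over $\PP^1$. Then $b\leq5$. If all the lines pass through one very general point $x\in X$ and $\mu=1$, then $b\leq1$.
\end{lem}

\begin{proof}
Put $L=a_0+a_1>0$, $c=a_1-a_0$ and $\theta=L-1$. Let $\phi$ be the class of a fibre. We have $C_0^2=-c$. The numbers $\alpha=A\cdot C_0$ and $\beta=B\cdot C_0$ are nonnegative, with sum $da_0+\mu c$. So $A$ and $B$ are nef, and
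\begin{equation}\label{AB}
A\cdot B=abc+a\beta+b\alpha\geq b\big((d-b)c+da_0\big)\geq bdL/2.
\end{equation}

The bundle of linear forms vanishing on the lines has summands of degree at least $-L$. Hence so does the bundle of forms of degree $d$ vanishing on them. Therefore forms of type $(d,\theta)$ surject onto $H^0(W,\OO(d,\theta))$. In particular, the space $\mathcal G$ of those vanishing on $\mu C_0$ surjects onto $H^0(A+B+\theta\phi)$.

Use the letters $A,B$ also for equations, so that $F(\xi_0v_0+\xi_1v_1)=\xi_1^\mu AB$. If $\partial_Gv_0=\partial_Gv_1=0$, then
\[ G(\xi_0v_0+\xi_1v_1)=\xi_1^\mu(A\,\partial_GB+B\,\partial_GA).\]
Nef divisors on $W$ have no higher cohomology. So the subspace $A\,H^0(B+\theta\phi)+B\,H^0(A+\theta\phi)$ of $H^0(A+B+\theta\phi)$ has codimension at least
\[ \chi(A+B+\theta\phi)-\chi(A+\theta\phi)-\chi(B+\theta\phi)+\chi(\theta\phi)=A\cdot B.\]
Thus the map $G\mapsto(\partial_Gv_0,\partial_Gv_1)$ on $\mathcal G$ has rank at least $A\cdot B$. Since $\partial_Gv_i$ has degree less than $a_i+L$, this rank is at most $3(n+2)L<3dL$. By \eqref{AB}, $b\leq5$.

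For the second assertion, translate the affine coordinates so that $x=(1:0:\dots:0)$. A count of transcendence degrees shows that the new coefficients of $F$ are algebraically independent, except that the coefficient of $x_0^d$ is zero. So in the new coordinates we can choose derivations $\partial_G$ as before for all $G\in\mathcal G$. Take $v_0=(1,0,\dots,0)$. Take $v_1$ with first coordinate zero and with some coordinate equal to $1$ at $t=0$. The rank above is then at most $2(n+1)L-1$. Here $c=L$, so \eqref{AB} gives $b(d-b)<2(n+1)\leq2(d-2)$. As $b\leq d/2$, we get $b\leq1$.
\end{proof}

\begin{cor}\label{structure}
Let $\Gamma\subset\PP^k\times X$ be irreducible, dominant over $X$, and generically finite of degree $1\leq m\leq d-2$ over $\PP^k$. Then its general fibre $Z_y$ spans a line $l_y\not\subset X$, and
\[ l_y\cdot X=Z_y+R_y,\qquad 2\leq\deg R_y<m-1.\]
The cycle $R_y$ has at most six distinct points. Every component of the variety $R\subset\PP^k\times X$ traced out by the $R_y$ has degree at most $5$ over $\PP^k$ and does not dominate $X$.
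\end{cor}

\begin{proof}
By Bertini's theorem, restriction to a very general line in $\PP^k$ gives a moving pencil. By Theorem \ref{collinear}, $Z_y$ is collinear and $m>d/2+1$. We have $l_y\not\subset X$ because $X$ is not uniruled. The components of $R$ have degree less than $d/2$, so by the same theorem none dominates $X$.

Apply Lemma \ref{ruled} over the line in $\PP^k$, taking for $A$ the curve traced out by $Z_y$ together with all vertical components. It shows that $R$ restricts to a curve of degree at most $5$, possibly together with the section $C_0$. Each component of $R$ stays irreducible on restriction, which gives the remaining assertions.
\end{proof}

For Theorem \ref{A} we must also bound the dimension of the image of $R$ in $X$.

\begin{lem}\label{product}
Let $\Sigma\subset X\times\PP^1$ be an irreducible surface dominating $\PP^1$, whose general fibre has degree $\delta\leq d/16$. Then $\Sigma=T\times\PP^1$ for a curve $T$.
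\end{lem}

\begin{proof}
Choose general coordinates defined over $\QQ$. For $2\leq i\leq n+1$ let $P_i(x_0,x_1,x_i,t)$ be the irreducible equation of the corresponding projection of $\Sigma$. By the Jacobian criterion, the $P_i$ generate the ideal of $\Sigma$ at its generic point. Let $e$ be the largest of their degrees in $t$, attained by $P_2$, say. We must show that $e=0$.

Suppose $e>0$. Choose $3e$ rational numbers $t_j$ at which every $P_i$ specializes to the reduced equation of the projection of $\Sigma_{t_j}$. The normal sheaf of the normalization of $\Sigma_{t_j}$ in $\PP$ is globally generated, so it has at most $2d\delta+\delta^2$ sections. Now
\[ 3e(2d\delta+\delta^2)<e\binom{d+2}2.\]
So there is a nonzero form $G(x_0,x_1,x_2,t)$ of type $(d,e-1)$ such that $\kappa(G|_{t=t_j})$ vanishes on the normalization of $\Sigma_{t_j}$ for every $j$.

By \eqref{chain}, $\partial_GP_i$ is proportional to $P_i$ at each $t_j$. The $2\times2$ minors of their coefficient vectors have degree at most $3e-1$ in $t$, so $\partial_GP_i\in K\cdot P_i$. Hence $\partial_G$ preserves the ideal of $\Sigma$ at its generic point, and $G=\partial_GF$ vanishes on $\Sigma$. Then $P_2$ divides $G$, although $G$ has smaller degree in $t$.
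\end{proof}

\begin{prop}\label{curve}
Assume $d\geq n+1000$. Let $R\subset\PP^n\times X$ be irreducible and generically finite of degree $1\leq m\leq5$ over $\PP^n$. Then its image in $X$ has dimension at most one.
\end{prop}

\begin{proof}
Suppose not, and restrict $R$ to a general line in $\PP^n$ to get a pencil. For general $(y,x)\in R$, the fibre of $R$ over $x$ has codimension at least two in $\PP^n$, so a general line through $y$ meets it only at $y$. Hence $f$ is birational onto its image. Transforming $R$ by a Cremona map replaces the line by a general translate of a rational curve of any given degree, and multiplies $h$ by that degree. So we may assume $h\geq d^3$. By Lemma \ref{fibre}, $\gamma\leq4h$.

In Set-Up \ref{setup} take $q=\lfloor d/32\rfloor\geq625$ and $s=2q$. A bad component $\Sigma$ would have $r_{\Sigma_t}(s)<\binom{s+2}2$ by \eqref{small}. Projection to a plane shows that $\Sigma_t$ would then be a curve of degree at most $s$. Lemma \ref{product} would give $h=\deg f(C)\leq s$, which is false. So Proposition \ref{lower} applies. As $s\leq d/16$, it gives
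\begin{equation}\label{thirtysix}
\rho(d)\geq\frac12\Big(\frac78\Big)^2-\frac5{256}>0.36.
\end{equation}

Suppose first that $w(1)\geq h/6+1$. Since $f$ is birational onto its image, the monodromy group of $D$ is the full symmetric group \cite[Ch.~III]{ACGH}. So any $w(1)$ points of $D$ impose independent conditions on forms of type $(1,\theta)$. Products of six such forms give $r_D(6,6\theta)=h$. By \eqref{sum} and \eqref{hzero},
\[ (d-5)h\leq r_C(d,6\theta)\leq9h+(n+1)(h+30\theta+1)<(n+980)h,\]
contrary to $d\geq n+1000$.

Suppose now that $w(1)<h/6+1$. Then
\[ r_C(1,\theta)\leq w(1)+h^0(\theta\Phi)\leq0.175h.\]
As in \eqref{rank}, the forms of type $(1,\theta)$ vanishing on $\nu(C)$ span over $K$ a space of linear forms of codimension at most $0.175q$. Choose a basis $\{P_i\}$ from among them. The common kernel $N'\subset N$ of the $dP_i$ has rank at most $0.175q$. By \eqref{chain}, each $dP_i(\kappa(G))$ lies in a fixed space of dimension $r_C(1,2\theta)\leq2r_C(1,\theta)$. There are fewer than $d$ forms $P_i$, so \eqref{hzero} gives
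\[ r_C(d,\theta)\leq0.35dh+9h+0.175q(h+5\theta+1)<0.36dh.\]
This contradicts \eqref{thirtysix}.
\end{proof}

\section{Proofs}

We begin with the computation of $\corr(X)$. Recall that it equals $\uirr(X)$ and is at most $d-1$.

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Gamma\subset\PP^n\times X$ be a correspondence of degree $m\leq d-2$, and use the notation of Corollary \ref{structure}. By Proposition \ref{curve}, the points of $R_y$ lie in a fixed closed set $X'\subset X$ of dimension at most one. The lines $l_y$ are not in $X$ and pass through its general point, so they form a family of dimension $n\geq3$. Hence $R_y$ cannot contain two distinct points, and $R_y=(d-m)\,p(y)$ for a rational map $p:\PP^n\dashrightarrow X'$.

The tangent lines to $X$ at one point form a $\PP^{n-1}$. So the image of $p$ is a rational curve, and the pairs $(p(y),l_y)$ are dense among the pointed tangent lines along it. If $d-m\geq3$, the second fundamental form of $X$ vanishes at every point of this curve. That is impossible, because the Gauss map of $X$ is finite. Therefore $m=d-2$, and $X$ contains a rational curve. By Voisin's theorem \cite{V1}, a very general $X$ with $n\geq3$ and $d\geq2n$ has no rational curves. This proves both lower bounds.

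Finally let $d\leq2n-1$, so that $X$ contains a line $L$. The pairs $(p,l)$ with $p\in L$ and $l$ tangent to $X$ at $p$ form a rational variety of dimension $n$. The cycles $l\cdot X-2p$ have degree $d-2$. They sweep out $X$, because the polar hypersurface of a general $x\in X$ meets $L$. Hence $\corr(X)\leq d-2$.
\end{proof}

For Theorem \ref{B}, the role of Proposition \ref{curve} is played by a divisibility statement, a variant of the classical double point formula. We use that, for very general $X$, no proper sub-Hodge structure of $H^n_{\rm prim}(X,\QQ)$ contains $H^{n,0}$ after complexification. Indeed, the smallest one containing $H^{n,0}$ is nonzero and invariant under monodromy, which acts irreducibly \cite[Ch.~3]{V2}.

\begin{lem}\label{index}
Let $\{l_\tau\}$ be a family of lines, not all in $X$, parametrized by an irreducible projective variety $T$ of dimension $n$. Let $p_1,p_2:T\dashrightarrow X$ be rational maps with $p_1(\tau)+p_2(\tau)\leq l_\tau\cdot X$ for general $\tau$, and assume that $p_1$ is not dominant. Then the number of $\tau$ for which $l_\tau$ passes through a general point $o\in\PP$ is divisible by $d-1$.
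\end{lem}

\begin{proof}
Let $\beta:M\to X\times X$ be the blow-up of the diagonal $\Delta$. It maps to the Grassmannian of lines. Let $\mathcal Q$ be the pull-back of the universal quotient bundle, so that $c_n(\mathcal Q)$ is the class of the condition of passing through $o$. The data define a rational map $T\dashrightarrow M$. If $\eta$ is the push-forward of $[T]$, the number in question is $\eta\cdot c_n(\mathcal Q)$.

The difference $\eta-\beta^*\beta_*\eta$ comes from an integral class on the exceptional divisor. There the lines are tangent to $X$, so $dF$ gives a surjection from $\mathcal Q$ onto the pull-back of $\OO_X(d-1)$. Thus the contribution of this difference is divisible by $d-1$.

It remains to treat $\beta_*\eta\cdot\beta_*c_n(\mathcal Q)$. Let $X\to\PP^n$ be the projection from $o$, and let $H_1,H_2$ be the hyperplane classes on $X\times X$. Then
\[ \beta_*c_n(\mathcal Q)=[X\times_{\PP^n}X]-[\Delta]=\sum_{i=0}^nH_1^iH_2^{n-i}-[\Delta].\]
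The class $\beta_*\eta$ acts on $H^*(X,\mathbf Z)$ as $p_{2*}p_1^*$. It kills $H^{n,0}$ because $p_1$ is not dominant, so it kills $H^n_{\rm prim}$. Let $\lambda_i\in\mathbf Z$ be its trace on $H^{2i}(X)$. Then
\[ \beta_*\eta\cdot H_1^iH_2^{n-i}=d\lambda_i,\qquad \beta_*\eta\cdot\Delta=\sum\lambda_i,\]
the second equality being the Lefschetz formula. The product is therefore $(d-1)\sum\lambda_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Since $\sirr(X)\leq\irr(X)\leq d-1$, we must exclude a dominant map $\varphi:X\times\PP^r\dashrightarrow\PP^{n+r}$ of degree at most $d-2$. Apply Corollary \ref{structure} to the image of its graph in $\PP^{n+r}\times X$. Let $Y$ be the closure of the family $\{l_y\}$ in the Grassmannian, and let $X'\subsetneq X$ be the image of $R$. For general $y$, the cycle $R_y$ is the part of $l_y\cdot X$ supported on $X'$. So $R_y$ and $Z_y$ depend only on $l_y$.

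For general $(x,z)\in X\times\PP^r$, the line $l_{\varphi(x,z)}$ passes through $x$. We claim that it does not depend on $z$. Otherwise, fix a very general $x$ and let $z$ move on a general line in $\PP^r$. This gives a nonconstant family of lines through $x$, with
\[ l_y\cdot X=x+(Z_y-x)+R_y,\qquad \deg(Z_y-x)\geq\deg R_y\geq2.\]
That contradicts the second part of Lemma \ref{ruled}.

It follows that the variety $\Gamma'$ of pairs $(l_y,x)$ with $x\in Z_y$ is birational to $X$, and that $\dim Y=n$. Let $\mathcal W$ be the family of lines over a resolution of $Y$, with evaluation map $\psi:\mathcal W\to\PP$. In the divisor $\psi^*X$, the component $\Gamma'$ has multiplicity one. Every other component maps into $X'$ or is a union of lines contained in $X$, so it does not dominate $X$. Hence $\psi_*\psi^*X=X$, and $\deg\psi=1$. In other words, exactly one line of $Y$ passes through a general point of $\PP$.

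Now consider the closure of the set of triples $(l_y,p_1,p_2)$ with $y$ general and $p_1+p_2\leq R_y$. It dominates $Y$, since $\deg R_y\geq2$. Let $T$ be a component dominating $Y$. As $R_y$ has at most six distinct points, $1\leq\deg(T\to Y)\leq36$. By Lemma \ref{index}, this degree is divisible by $d-1$, a contradiction.
\end{proof}

\end{document}
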